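\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the \'etale homotopy type of Zariski pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be an ideal in the Jacobson radical of an arbitrary commutative ring $A$. We show that the relative \'etale cohomology of the pair $(A,I)$ is computed by fundamental groups, which gives a non-henselian counterpart of Gabber's affine base change theorem. It follows that $\Spec A$ is a $K(\pi,1)$ if and only if $\Spec A/I$ is, and that Achinger's $K(\pi,1)$ theorem for $A$ and $A[1/p]$ holds as soon as $p$ lies in the Jacobson radical.
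\end{abstract}

\maketitle

\footnotetext{\emph{2020 Mathematics subject classification}: 14F35 (primary), 14F20, 13J15 (secondary). \emph{Keywords}: \'etale cohomology, fundamental group, Zariski pair, $K(\pi,1)$ scheme.}

\section{Introduction}

Michael Artin showed in (\cite{SGA4} XI) that a smooth variety of characteristic zero is covered by Zariski open subsets which are $K(\pi,1)$: their \'etale cohomology with finite locally constant coefficients is the cohomology of their fundamental group. For the needs of $p$-adic Hodge theory, Gerd Faltings proved in \cite{Faltings} that any point of a smooth scheme over a $p$-adic discrete valuation ring has a Zariski neighborhood whose generic fiber is a $K(\pi,1)$. Piotr Achinger extended this in \cite{Achinger1} to log smooth models, using \'etale neighborhoods. He later proved in \cite{Achinger2} that $\Spec A$ and $\Spec A[1/p]$ are $K(\pi,1)$ for any noetherian ring $A$ which is henselian along $p$.

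These results leave open what happens Zariski-locally on a model which is not smooth. The henselian hypothesis is used through two facts: the finite \'etale covers of a closed subscheme lift to its henselization, and the relative cohomology of a henselian pair vanishes, by a theorem of Ofer Gabber \cite{Gabber}. Both fail for a \emph{Zariski pair}, that is, for a ring $A$ with an ideal $I$ contained in its Jacobson radical. The closest substitute known to us concerns local rings and invertible coefficients, where cohomology is generated by symbols (see \cite{Kerz} over a field and \cite{Luders} over a discrete valuation ring). We give here a substitute for both facts which holds for every Zariski pair, with no condition on the singularities, the characteristic or the order of the coefficients.

Let $(A,I)$ be a Zariski pair, and set $X=\Spec A$ and $Z=\Spec A/I$. In the third section we prove that any finite \'etale cover of $Z$ is dominated by the restriction of a finite \'etale cover of $X$ (Theorem \ref{thm-lift}). The point is that the idempotents of an \'etale algebra are the solutions of a system of quadratic equations, and such a system can always be lifted.

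The fourth and fifth sections contain the main result (Theorem \ref{thm-main}): \emph{for any finite abelian group $\Lambda$ and any $n\geq2$, every class in the relative \'etale cohomology group $H^n(A,I;\Lambda)$ dies on a finite \'etale cover of $X$ which is totally split over $Z$.} Relative cohomology depends only on the ring without unit $I$. When $I$ is an algebra over a field, we use the norm residue theorem and a computation with symbols. In general we pass to $\prod I/\bigoplus I$, which is built from henselian ideals and from pieces of equal characteristic.

In the last section we deduce that $X$ is a $K(\pi,1)$ if and only if $Z$ is. If $Z$ is connected, then $\pi_1(Z)$ injects into $\pi_1(X)$, and for any finite locally constant sheaf $F$ on $X$ there is an exact sequence
$$\cdots\rightarrow H^n(\pi_1(X),F)\rightarrow H^n(X,F)\oplus H^n(\pi_1(Z),F)\rightarrow H^n(Z,F)\rightarrow H^{n+1}(\pi_1(X),F)\rightarrow\cdots$$
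For $I=fA$, the same statements compare $\Spec A[1/f]$ with $\Spec A^h[1/f]$, where $A^h$ is the henselization (Theorem \ref{thm-MV}). Consequently $\Spec A$ and $\Spec A[1/p]$ are $K(\pi,1)$ whenever $p$ lies in the Jacobson radical of $A$. In particular $\Spec\mathcal{O}_{\mathcal{X},x}[1/p]$ is a $K(\pi,1)$ for any scheme $\mathcal{X}$ and any point $x$ of residue characteristic $p$. This is the limit form of Faltings' lemma for arbitrary models. We do not claim that such a model has $K(\pi,1)$ neighborhoods of finite type.

\section{Notation}

Rings are commutative and are not assumed to be noetherian. Cohomology of schemes is \'etale cohomology, and $\Lambda$ always denotes a finite abelian group.

\subsection{Pairs and covers.}\label{subsect-pairs}
A \emph{pair} $(A,I)$ is a ring with an ideal. It is a Zariski pair if and only if $1+I$ consists of units, and in this case $\Spec A/I$ contains all the closed points of $\Spec A$. If $B$ is integral over $A$, then $(B,IB)$ is again a Zariski pair.

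We use the following properties of henselian pairs (see \cite{Stacks} Tag 09XD). A pair with nilpotent ideal is henselian. Henselian pairs are stable under products, filtered colimits, integral base change and passage to a smaller ideal. Being henselian depends only on the ring without unit $I$. If $(A,I)$ is henselian, then finite \'etale $A$-algebras are equivalent to finite \'etale $A/I$-algebras.

A \emph{cover} is a finite \'etale surjective morphism. We use the same word for the corresponding algebra. A cover $Y''\rightarrow Y$ \emph{dominates} $Y'\rightarrow Y$ if there is a $Y$-morphism $Y''\rightarrow Y'$. If $Y'\rightarrow Y$ has constant degree $r$, we denote by $\Fr(Y')$ the scheme of bijections from $\{1,\dots,r\}$ to $Y'$. It is a torsor over $Y$ under the symmetric group, and it trivializes $Y'$.

\begin{defn}
A \emph{split cover} of a Zariski pair $(A,I)$ is a finite \'etale $A$-algebra $B$ such that $B/IB\simeq(A/I)^r$ as an $A/I$-algebra, for some $r\geq1$.
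\end{defn}

Split covers are stable under composition, under base change along morphisms of Zariski pairs, and under $\Fr$.

\subsection{Relative cohomology.}
Let $(A,I)$ be a pair and let $j$ be the inclusion of the complement of $\Spec A/I$ in $\Spec A$. We set
$$H^n(A,I;\Lambda):=H^n(\Spec A,j_!\Lambda).$$
These groups are functorial in the pair and commute with filtered colimits of pairs. For $J\subset I$ there is an exact sequence
$$\cdots\rightarrow H^n(A,J;\Lambda)\rightarrow H^n(A,I;\Lambda)\rightarrow H^n(A/J,I/J;\Lambda)\rightarrow H^{n+1}(A,J;\Lambda)\rightarrow\cdots$$
and $H^n(A,A;\Lambda)$ is the usual group $H^n(A,\Lambda)$. A class in $H^n(A,I;\Lambda)$ \emph{dies on} an $A$-algebra $B$ if its image in $H^n(B,IB;\Lambda)$ is zero. The first result below is due to Gabber (\cite{Gabber} Theorem 1, see also \cite{Huber}). For the second we refer to Bhatt and Mathew (\cite{BM} Theorem 5.4).

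\begin{thm}\label{thm-gabber}
If $(A,I)$ is henselian, then $H^n(\Spec A,F)\simeq H^n(\Spec A/I,F)$ for any torsion sheaf $F$ and any $n$. In particular $H^n(A,I;\Lambda)=0$.
\end{thm}

\begin{thm}\label{thm-excision}
If a morphism of pairs $(A,I)\rightarrow(A',I')$ induces a bijection $I\rightarrow I'$, then $H^n(A,I;\Lambda)\rightarrow H^n(A',I';\Lambda)$ is an isomorphism for any $n$.
\end{thm}

\subsection{Symbols.}
Let $\ell$ be a prime, let $k$ be a field with a chosen primitive $\ell$-th root of unity, and let $R$ be a $k$-algebra. Kummer theory attaches to $u\in R^{\times}$ a class in $H^1(R,\ZZ/\ell)$. The cup product of the classes of $u_1,\dots,u_n$ is the \emph{symbol} $(u_1,\dots,u_n)$. Symbols are multilinear and antisymmetric, and $(1-u,u)=0$ if $u$ and $1-u$ are units. The next theorem is deduced by Kerz (\cite{Kerz} Theorem 7.8) from the norm residue theorem of Rost and Voevodsky \cite{Voevodsky}.

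\begin{thm}\label{thm-kerz}
If $k$ is infinite and $R$ is local, then $H^n(R,\ZZ/\ell)$ is generated by symbols for any $n\geq1$.
\end{thm}

\subsection{$K(\pi,1)$ schemes.}
An affine scheme $Y$ is a $K(\pi,1)$ if, for any finite locally constant abelian sheaf $F$ and any $n\geq1$, every class in $H^n(Y,F)$ dies on a cover of $Y$. The condition always holds for $n=1$. For connected $Y$ it means that $H^*(\pi_1(Y),F)\simeq H^*(Y,F)$ for all $F$ (see \cite{Achinger1} Section 3). It is preserved by finite disjoint unions, nilpotent thickenings, filtered limits of affine schemes and passage to a cover. The following is proved in \cite{Achinger2}, and will be used only in Section \ref{subsect-applications}.

\begin{thm}\label{thm-achinger}
Every affine $\FF_p$-scheme is a $K(\pi,1)$. If $A$ is noetherian and $(A,pA)$ is henselian, then $\Spec A[1/p]$ is a $K(\pi,1)$.
\end{thm}

\subsection{Reduced powers.}
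For a ring or an ideal $A$ we set
$$A^*:=\prod_{s\geq1}A\Big/\bigoplus_{s\geq1}A=\varinjlim_t\,\prod_{s\geq t}A.$$
If $(A,I)$ is a Zariski pair or a henselian pair, so is $(A^*,I^*)$. The diagonal gives a morphism $(A,I)\rightarrow(A^*,I^*)$. At each stage of the colimit, the projection on the factor $s=t$ is a retraction of the diagonal.

\section{The scheme of idempotents}

\subsection{A universal family of covers.}
Let $r\geq1$ and let $\mathcal{A}_r$ be the affine space over $\ZZ$ of systems $Q=(Q_1,\dots,Q_r)$ of quadratic forms in $x_1,\dots,x_r$. Consider the closed subscheme $\mathcal{W}\subset\mathbb{P}^r\times\mathcal{A}_r$ with equations
$$Q_i(x_1,\dots,x_r)=x_0x_i\qquad(1\leq i\leq r).$$
Let $\Delta$ be the Jacobian determinant of these equations with respect to $x_1,\dots,x_r$. The locus $\{x_0\Delta=0\}$ of $\mathcal{W}$ has closed image in $\mathcal{A}_r$, and we denote by $\mathcal{U}_r$ the open complement of this image. Over $\mathcal{U}_r$ the scheme $\mathcal{W}$ is proper, affine and \'etale. We thus obtain a finite \'etale morphism $\mathcal{W}_r\rightarrow\mathcal{U}_r$.

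The system $(x_1^2,\dots,x_r^2)$ lies in $\mathcal{U}_r(\ZZ)$: its solutions are the points with $x_0=1$ and $x_i\in\{0,1\}$, where $\Delta=\pm1$. Since $\mathcal{U}_r$ is connected, $\mathcal{W}_r$ has degree $2^r$. We set $\mathcal{P}_r:=\Fr(\mathcal{W}_r)$.

\begin{lem}\label{lem-squaring}
Let $B$ be a finite \'etale algebra over a ring $R$, with a basis $b_1,\dots,b_r$, $r\geq1$. Define $Q\in\mathcal{A}_r(R)$ by $(\sum x_ib_i)^2=\sum Q_i(x)b_i$. Then $Q$ lies in $\mathcal{U}_r(R)$, and $Q^*\mathcal{P}_r$ dominates $\Spec B$.
\end{lem}

\begin{proof}
Over a geometric point of $\Spec R$ the algebra $B$ is a product of copies of the base field, so that $Q$ is conjugate to $(x_1^2,\dots,x_r^2)$ by a linear change of coordinates. This gives the first claim.

The scheme $Q^*\mathcal{W}_r$ represents the idempotents of $B$. Its geometric fibers are the sets of subsets of the geometric fibers of $\Spec B$. The idempotent of the diagonal in $B\otimes_RB$ defines a morphism $\Spec B\rightarrow Q^*\mathcal{W}_r$ which sends a point to the corresponding singleton. It is therefore an open and closed immersion. After base change to $Q^*\mathcal{P}_r$, the cover $\Spec B$ becomes open and closed in a trivial cover. Hence it has a section.
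\end{proof}

\begin{prop}\label{prop-universal}
Any cover of an affine scheme $\Spec R$ is dominated by $Q^*\mathcal{P}_r$ for some $r$ and some $Q\in\mathcal{U}_r(R)$.
\end{prop}

\begin{proof}
We may replace the given cover $\Spec B$ by one which dominates it. Taking several copies of it over each of the finitely many loci where its degree is constant, we may assume that the degree is constant. Applying $\Fr$, we may assume that it is a torsor under a finite group, of order $d$ say. Then $B\otimes_RB\simeq B^d$.

Since $B$ is a faithful finitely generated projective module, there are an $R$-module $L$ and an integer $s\geq1$ with $B\otimes_RL\simeq R^s$ (\cite{Bass} IX.4.6). We get
$$B^s\simeq B\otimes_RB\otimes_RL\simeq(B\otimes_RL)^d\simeq R^{sd}.$$
So Lemma \ref{lem-squaring} applies to the algebra $B^s$, whose spectrum dominates $\Spec B$.
\end{proof}

\subsection{Lifting covers up to domination.}
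The approximation argument in the third part of the next proof is a form of Gabber's method of Cauchy sequences (see \cite{BC} Section 2).

\begin{thm}\label{thm-lift}
Let $(A,I)$ be a Zariski pair.
\begin{enumerate}
\item Any cover of $\Spec A/I$ is dominated by the pull-back of a cover of $\Spec A$.
\item Let $(A,I)\rightarrow(A',I')$ be a morphism of Zariski pairs with $I\rightarrow I'$ surjective. Any split cover of $(A',I')$ is dominated by the pull-back of a split cover of $(A,I)$.
\item Suppose that $I=fA$ and let $A^h$ be the henselization of $(A,I)$. Any cover of $\Spec A^h[1/f]$ is dominated by the pull-back of a cover of $\Spec A[1/f]$.
\end{enumerate}
\end{thm}

\begin{proof}
A point of $\mathcal{A}_r(A)$ whose reduction lies in $\mathcal{U}_r(A/I)$ lies in $\mathcal{U}_r(A)$, because an open subset of $\Spec A$ containing all the closed points is the whole space. Thus $\mathcal{U}_r(A)\rightarrow\mathcal{U}_r(A/I)$ is surjective, and (1) follows from Proposition \ref{prop-universal}.

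Let $B'$ be a split cover of $(A',I')$. Lift the standard idempotents of $(A'/I')^r$ to elements of $B'$. They form a basis, by Nakayama's lemma and the projectivity of $B'$. In this basis the system of Lemma \ref{lem-squaring} is $(x_i^2+q'_i)_i$, where the forms $q'_i$ have coefficients in $I'$. Lift them to forms $q_i$ with coefficients in $I$. Then $Q=(x_i^2+q_i)_i$ lies in $\mathcal{U}_r(A)$, and $Q^*\mathcal{P}_r$ is a split cover whose pull-back dominates $\Spec B'$. This proves (2).

For (3) we may divide $A$ by its $f$-power torsion, so that $f$ is a nonzerodivisor in $A$, in $R:=A^h$ and in $R^*$. By Proposition \ref{prop-universal} it is enough to treat the cover $Q^*\mathcal{P}_r$ with $Q\in\mathcal{U}_r(R[1/f])$. Since $A/f^sA=R/f^sR$ for all $s$, there are points $Q^{(s)}\in\mathcal{A}_r(A[1/f])$ such that $Q^{(s)}-Q$ has coefficients in $f^sR$.

The ideal $\mathfrak{a}=\bigcap_if^iR^*$ of $R^*$ satisfies $f\mathfrak{a}=\mathfrak{a}$, so it is also an ideal of $R^*[1/f]$. It is contained in $fR^*$, hence the pair $(R^*[1/f],\mathfrak{a})$ is henselian by Section \ref{subsect-pairs}. The point
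$$\widetilde{Q}:=Q+(Q^{(s)}-Q)_s\in\mathcal{A}_r(R^*[1/f])$$
is congruent to $Q$ modulo $\mathfrak{a}$. Therefore $\widetilde{Q}$ lies in $\mathcal{U}_r$, and $\widetilde{Q}^*\mathcal{P}_r\simeq Q^*\mathcal{P}_r$ over $R^*[1/f]$. Both assertions already hold over $(\prod_{s\geq t}R)[1/f]$ for some $t$. Projecting on the factor $s=t$, we find that $Q^{(t)}$ lies in $\mathcal{U}_r(R[1/f])$ and that $Q^{(t)}$ and $Q$ define isomorphic covers of $\Spec R[1/f]$. Finally $A\rightarrow R$ is faithfully flat since $(A,I)$ is a Zariski pair. Hence $Q^{(t)}$ lies in $\mathcal{U}_r(A[1/f])$.
\end{proof}

\subsection{Polynomials with small roots.}
For $m\geq1$ we set
$$P_{m,\eps}(T):=\prod_{i=1}^m(T-\eps^i)\quad\mbox{and}\quad M(m):=2m^2+1.$$

\begin{prop}\label{prop-roots}
Let $(A,I)$ be a Zariski pair, let $\eps\in I$, and let $h\in A[T]$ have degree $<m$. There are a split cover $B$ of $(A,I)$ and elements $y_1,\dots,y_m\in IB$ such that
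$$P_{m,\eps}(T)+\eps^{M(m)}h(T)=\prod_{i=1}^m(T-y_i).$$
\end{prop}

\begin{proof}
The case $m=1$ is clear, so let $m\geq2$. We write $P=P_{m,\eps}$, $M=M(m)$ and $G=P+\eps^Mh$. It is enough to treat the universal case, where $A$ is the localization of $\ZZ[\eps,h_0,\dots,h_{m-1}]$ at the multiplicative set $1+(\eps)$, and $I=\eps A$.

For $i<j$, the difference $\eps^i-\eps^j$ is $\eps^i$ times a unit. Hence the Lagrange polynomials $L_1,\dots,L_m$ of degree $<m$, defined by $L_i(\eps^j)=\delta_{ij}$, lie in $\eps^{-m^2}A[T]$. They form a basis of $A[1/\eps][T]/(G)$ over $A[1/\eps]$. The polynomial $L_iL_j-\delta_{ij}L_i$ vanishes at the roots of $P$, so it equals $PD_{ij}$ with $D_{ij}\in\eps^{-2m^2}A[T]$. Since $P\equiv-\eps^Mh$ modulo $G$, the remainder $g_{ij}$ of its division by $G$ lies in $\eps A[T]$. We obtain
$$L_iL_j\equiv\delta_{ij}L_i+\sum_{v=1}^mg_{ij}(\eps^v)L_v\pmod G,\qquad g_{ij}(\eps^v)\in\eps A.$$
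As $\sum L_i=1$, the module $B_1=\bigoplus AL_i$ is a subalgebra of $A[1/\eps][T]/(G)$, and $B_1/\eps B_1\simeq(A/\eps A)^m$. Its discriminant is a unit, so $B_1$ is a split cover.

The element $T=\sum\eps^iL_i$ lies in $\eps B_1$. Its characteristic polynomial is $G$, as one checks after inverting $\eps$. Let $\Spec B=\Fr(\Spec B_1)$. Then $B_1\otimes_AB\simeq B^m$, and we take for the $y_i$ the components of $T$.
\end{proof}

\section{Relative cohomology in equal characteristic}

We fix a prime $\ell$. Until Theorem \ref{thm-main} the coefficients are $\ZZ/\ell$, and we omit them.

\subsection{Effaceable pairs.}

\begin{defn}
A Zariski pair $(A,I)$ is \emph{effaceable} if every class in $H^n(A,I)$, for every $n\geq2$, dies on a split cover of $(A,I)$.
\end{defn}

\begin{prop}\label{prop-invariance}
Let $(A,I)\rightarrow(A',I')$ be a morphism of Zariski pairs with $I\rightarrow I'$ bijective. Then $(A,I)$ is effaceable if and only if $(A',I')$ is.
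\end{prop}

\begin{proof}
By Theorem \ref{thm-excision} we have $H^n(A,I)=H^n(A',I')$. Let $B$ be a split cover of $(A,I)$ and set $B'=B\otimes_AA'$. The map
\begin{equation}\label{eq-ideals}
IB=I\otimes_AB\longrightarrow I'\otimes_AB=I'B'
\end{equation}
is bijective. By Theorem \ref{thm-excision} again, a class dies on $B$ if and only if it dies on $B'$. Every split cover of $(A',I')$ is dominated by such a $B'$, by Theorem \ref{thm-lift}(2).
\end{proof}

Suppose that the ring without unit $I$ is an algebra over a ring $S$, and let $S\oplus I$ be the $S$-algebra obtained by adjoining a unit. Applying the proposition to
$$(A,I)\longleftarrow(\ZZ\oplus I,I)\longrightarrow(S\oplus I,I),$$
we see that $(A,I)$ is effaceable if and only if $(S\oplus I,I)$ is.

\begin{prop}\label{prop-devissage}
Let $(A,I)$ be a Zariski pair and let $J\subset I$ be an ideal such that $(A/J,I/J)$ is effaceable. Assume that $(B,JB)$ is effaceable for every split cover $B$ of $(A,I)$, which is the case if $(A,J)$ is henselian. Then $(A,I)$ is effaceable.
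\end{prop}

\begin{proof}
Let $\alpha\in H^n(A,I)$ with $n\geq2$. Its image in $H^n(A/J,I/J)$ dies on a split cover. By Theorem \ref{thm-lift}(2), it dies on $B/JB$ for some split cover $B$ of $(A,I)$. The image of $\alpha$ in $H^n(B,IB)$ then comes from a class in $H^n(B,JB)$. This class dies on a split cover $C$ of $(B,JB)$. Now $C$ is a split cover of $(A,I)$, and $\alpha$ dies on it.

If $(A,J)$ is henselian then so is $(B,JB)$, and $H^n(B,JB)=0$ by Theorem \ref{thm-gabber}.
\end{proof}

\subsection{Modifications of a local ring.}
Let $k_0$ be a prime field and let $R=k_0\oplus J$ be a local $k_0$-algebra with maximal ideal $J$. Since $R\rightarrow k_0$ has a section, one has
\begin{equation}\label{eq-kernel}
H^n(R,J)=\ker\bigl(H^n(R)\rightarrow H^n(k_0)\bigr).
\end{equation}

\begin{defn}
A \emph{modification} of $R$ is an $R$-algebra of the form $R'=k_0\oplus JB\subset B$, where $B$ is a split cover of $(R,J)$.
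\end{defn}

The ring $R'$ is local, with maximal ideal $JB$ and residue field $k_0$. If $C$ is a split cover of $(R',JB)$, then $C\otimes_{R'}B$ is a split cover of $(R,J)$, and by (\ref{eq-ideals}) these two covers define the same modified ring. So a modification of $R'$ is a modification of $R$, and we may modify finitely many times in the course of a proof. Note that the factorization of Proposition \ref{prop-roots} takes place over a modification.

In the rest of this subsection, $\ell$ is invertible in $k_0$ and $k/k_0$ is a finite Galois extension. The ring $R_k=R\otimes_{k_0}k$ is local with maximal ideal $J_k=J\otimes_{k_0}k$.

\begin{lem}\label{lem-depth}
Let $M\geq1$. Any element of $1+J_k$ is the product of the $\ell$-th power of a unit and of finitely many elements $1+\eps^Mb$, with $\eps\in J$ and $b\in R_k$.
\end{lem}

\begin{proof}
Let $y\in J_k$, and choose $\eps_1,\dots,\eps_s\in J$ with $y\in\sum\eps_iR_k$. Modulo $\sum\eps_i^MR_k$ the element $y$ is nilpotent, so $1+y$ is an $\ell$-th power. Up to the $\ell$-th power of a unit, $1+y$ is therefore of the form $1+\sum\eps_i^Mb_i$. The partial sums $u_v=1+\sum_{i\leq v}\eps_i^Mb_i$ are units, and $u_v/u_{v-1}$ lies in $1+\eps_v^MR_k$.
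\end{proof}

We now assume that $k$ contains a primitive $\ell$-th root of unity.

\begin{lem}\label{lem-norm}
Let $x\in1+J$ and $w\in R_k^{\times}$. There is a modification $R'$ of $R$ such that $(x,w)=0$ in $H^2(R'_k)$.
\end{lem}

\begin{proof}
There is a cover $E$ of $R$ such that $w$ is an $\ell$-th power in $E_k=E\otimes_{k_0}k$. Indeed $R_k\otimes_{k_0}k$ is a product of copies of $R_k$, and it suffices to adjoin to $R_k$ an $\ell$-th root of each component of $w$.

We may assume that $E$ is generated over $R$ by a unit $\theta$. By Nakayama's lemma, this is a condition on the \'etale $k_0$-algebra $E/JE$, and it holds if $k_0=\QQ$. Suppose that $E/JE=\prod_{i=1}^s\FF_{p^{d_i}}$. We replace $E$ by $E\otimes_{\FF_p}\FF_{p^q}$ for a large prime $q$. The residue algebra becomes $\prod_{i=1}^s\FF_{p^{qd_i}}$. It is generated by a unit, because there are at least $s$ monic irreducible polynomials of each degree $qd_i$.

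Let $d$ be the rank of $E$ and let $\varphi$ be the characteristic polynomial of $\theta$. By Lemma \ref{lem-depth}, applied to the trivial extension of $k_0$, we may assume that
$$x=1+\delta\quad\mbox{with }\delta\in\eps^{M(d)}R\mbox{ and }\eps\in J.$$
Set $P=P_{d,\eps}$ and $a=-P(\theta)/\varphi'(\theta)\in E$. Expanding the norm from $E[T]$ to $R[T]$, we get
$$N(T-\theta+\delta a)=\varphi(T)+\delta\,t(T)+\delta^2g(T),\qquad t(T)=\mathrm{Tr}\Bigl(a\,\frac{\varphi(T)}{T-\theta}\Bigr),$$
where $t$ and $g$ have degree $<d$. One has $t(\theta)=a\varphi'(\theta)=(\varphi-P)(\theta)$, hence $t=\varphi-P$. It follows that
$$N(T-\theta+\delta a)=x\,N(T-\theta)-\delta\bigl(P(T)-\delta g(T)\bigr).$$
By Proposition \ref{prop-roots}, the polynomial $P-\delta g$ has a root $y$ in the maximal ideal of a modification $R'$. The elements $y-\theta$ and $y-\theta+\delta a$ are units of $E'=E\otimes_RR'$, and their quotient
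$$z=(y-\theta+\delta a)/(y-\theta)$$
has norm $x$. By the projection formula, $(x,w)$ is the trace from $E'_k$ to $R'_k$ of $(z,w)$. This last symbol is zero since $w$ is an $\ell$-th power in $E'_k$.
\end{proof}

In the next lemma the first entry is defined over $k$, whereas the cover has to split over $k_0$. We adapt the argument by which Bass and Tate rewrite symbols with linear entries (\cite{BT} I.5).

\begin{lem}\label{lem-symbol}
Let $e\in1+J_k$ and $w\in R_k^{\times}$. There is a modification $R'$ of $R$ such that $(e,w)=0$ in $H^2(R'_k)$.
\end{lem}

\begin{proof}
The group $k^{\times}$ is generated by the elements $\neq0,1$ which generate the extension $k/k_0$. If $k$ is finite, take a generator of the nontrivial cyclic group $k^{\times}$. If $k_0=\QQ$, these elements form a nonempty Zariski open subset of the $\QQ$-vector space $k$, so any element of $k^{\times}$ is a quotient of two of them. Their lifts therefore generate $R_k^{\times}$, and we may assume that $w$ is such a lift. Then $\eta=w-1$ is a unit, and $1,\eta,\dots,\eta^{m-1}$ is a basis of $R_k$ over $R$, where $m=[k:k_0]$.

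By Lemma \ref{lem-depth} we may assume that $e=1+\eps^{M(m)}b$ with $\eps\in J$. Set $P=P_{m,\eps}$ and write $bP(\eta)=h(\eta)$, where $h\in R[T]$ has degree $<m$. After a modification, Proposition \ref{prop-roots} gives $y_1,\dots,y_m\in J$ such that
$$e=\frac{P(\eta)+\eps^{M(m)}h(\eta)}{P(\eta)}=\prod_{i=1}^m\frac{(1+y_i)-w}{(1+\eps^i)-w}.$$
It remains to treat the symbols $(x-w,w)$ with $x\in1+J$. The relation $(1-w/x,w/x)=0$ yields
$$(x-w,w)=(x,w)+(1-w/x,w)=(x,w)-(x,1-w/x),$$
and Lemma \ref{lem-norm} applies to both terms.
\end{proof}

\subsection{Ideals which are algebras over a field.}

\begin{prop}\label{prop-field}
Let $(A,I)$ be a Zariski pair such that $I$ is an algebra over a field. Then $(A,I)$ is effaceable.
\end{prop}

\begin{proof}
By Proposition \ref{prop-invariance} we may assume that the pair is $(R,J)$, with $R=k_0\oplus J$ and $k_0$ a prime field. Let $\alpha\in H^n(R,J)$ with $n\geq2$. If $k_0=\FF_\ell$, then $H^n(R)=0$ by the Artin--Schreier sequence, and $\alpha=0$ by (\ref{eq-kernel}). So assume that $\ell$ is invertible in $k_0$.

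For a modification $R'=k_0\oplus JB$, Theorem \ref{thm-excision} and (\ref{eq-kernel}) give
$$H^n(B,JB)=H^n(R',JB)\subset H^n(R').$$
Hence it is enough to find a modification such that $\alpha$ vanishes in $H^n(R')$.

Let $k_\infty$ be $\QQ(\mu_\ell)$ if $k_0=\QQ$, and the union of the finite extensions of $k_0$ of degree prime to $\ell$ otherwise. This is an infinite field containing $\mu_\ell$, and $R\otimes_{k_0}k_\infty$ is local. By Theorem \ref{thm-kerz}, $\alpha$ becomes a sum of symbols over $R_k$ for some finite subextension $k/k_0$ containing $\mu_\ell$. The degree $[k:k_0]$ is prime to $\ell$.

Write each entry of these symbols as the product of an element of $k^{\times}$ and an element of $1+J_k$, and expand. The terms whose entries all lie in $k^{\times}$ add up to the restriction of $\alpha$ to $H^n(k)$, which is zero. Since $n\geq2$, each of the other terms is, up to sign, the cup product of a symbol $(e,w)$, where $e\in1+J_k$, with a class of degree $n-2$. By Lemma \ref{lem-symbol}, $\alpha$ vanishes in $H^n(R'_k)$ for some modification $R'$. The map $H^n(R')\rightarrow H^n(R'_k)$ is injective, since its composition with the trace is multiplication by $[k:k_0]$.
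\end{proof}

\section{Relative cohomology of arbitrary Zariski pairs}

\subsection{Two classes of effaceable pairs.}

\begin{lem}\label{lem-divisible}
Let $(A,I)$ be a Zariski pair such that the abelian group $I$ is divisible. Then $(A,I)$ is effaceable.
\end{lem}

\begin{proof}
The torsion subgroup $J$ of $I$ is an ideal of $A$, and $JI=0$ because $I$ is divisible. Hence $(A,J)$ is henselian. The quotient $I/J$ is an algebra over $\QQ$. We conclude by Propositions \ref{prop-field} and \ref{prop-devissage}.
\end{proof}

\begin{lem}\label{lem-product}
Let $(A,I)$ be a Zariski pair such that $I$ is an algebra over a product of fields $S$. Then $(A,I)$ is effaceable.
\end{lem}

\begin{proof}
We may assume that $A=S\oplus I$. Let $\alpha\in H^n(A,I)$ with $n\geq2$. For a prime ideal $\mathfrak{p}$ of $S$, the local ring $S_{\mathfrak{p}}$ is a field. It is the filtered colimit of the rings $eS$, where $e$ runs over the idempotents of $S$ not in $\mathfrak{p}$. Thus $(S_{\mathfrak{p}}\oplus I_{\mathfrak{p}},I_{\mathfrak{p}})$ is the colimit of the Zariski pairs $(eA,eI)$, and it is effaceable by Proposition \ref{prop-field}. Therefore $\alpha$ dies on a split cover of $(eA,eI)$ for some $e\notin\mathfrak{p}$.

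By quasi-compactness of $\Spec S$, there is a decomposition $1=e_1+\dots+e_s$ into orthogonal idempotents such that $\alpha$ dies on a split cover $B_i$ of each $(e_iA,e_iI)$. Replacing each $B_i$ by a product of copies of itself, we may assume that they have the same rank. Then $\prod B_i$ is a split cover of $(A,I)$ on which $\alpha$ dies.
\end{proof}

\subsection{The main theorem.}
The ideal $J$ in the following proof plays the role of the ideal of infinitely divisible elements in the method of Ax and Kochen \cite{AK}.

\begin{thm}\label{thm-main}
Let $(A,I)$ be a Zariski pair, let $\Lambda$ be a finite abelian group and let $n\geq2$. Every class in $H^n(A,I;\Lambda)$ dies on a split cover of $(A,I)$.
\end{thm}

\begin{proof}
Split covers are stable under composition. By the long exact sequence in the coefficients and induction on the order of $\Lambda$, it suffices to treat $\Lambda=\ZZ/\ell$ for all Zariski pairs.

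We first show that $(A^*,I^*)$ is effaceable. Let $\rho_s$ be the product of the primes $\leq s$. For fixed $m\geq1$ and large $s$, the number $s!/m$ is an integer divisible by $\rho_s$. So we may define ideals $J\subset K\subset I^*$ of $A^*$ by
$$J:=\bigcup_{m\geq1}(s!/m)_s\cdot I^*\quad\mbox{and}\quad K:=(\rho_s)_s\cdot I^*.$$

The quotient $I^*/K$ is an algebra over $\prod_s\ZZ/\rho_s$, which is a product of fields. By Lemma \ref{lem-product}, the pair $(A^*/K,I^*/K)$ is effaceable.

For each $s$ the ideal $\rho_sI/s!I$ of $A/s!I$ is nilpotent. The product over $s$ of these pairs is therefore henselian, and so is its quotient $(A^*/J,K/J)$. By Proposition \ref{prop-devissage}, the pair $(A^*/J,I^*/J)$ is effaceable.

The group $J$ is divisible, hence so is $JB$ for any split cover $B$ of $(A^*,I^*)$. By Lemma \ref{lem-divisible} and Proposition \ref{prop-devissage}, the pair $(A^*,I^*)$ is effaceable.

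Now let $\alpha\in H^n(A,I)$. Its image under the diagonal dies on a split cover of $(A^*,I^*)$. This cover, its splitting and the vanishing of the class all descend to a stage
$$\Bigl(\prod_{s\geq t}A,\ \prod_{s\geq t}I\Bigr)$$
of the filtered colimit. Base change along the projection on the factor $s=t$ gives a split cover of $(A,I)$. Since this projection is a retraction of the diagonal, $\alpha$ dies on that cover.
\end{proof}

\begin{cor}\label{cor-neighborhood}
Let $Z$ be a closed subscheme of an affine scheme $Y$. Call \emph{split neighborhood} of $Z$ a cover of a Zariski open neighborhood of $Z$ whose restriction to $Z$ is a disjoint union of copies of $Z$.
\begin{enumerate}
\item For $n\geq2$, any class in $H^n(Y,\Lambda)$ which vanishes on $Z$ vanishes on a split neighborhood.
\item For $n\geq1$ and $\beta\in H^n(Z,\Lambda)$, there is a class on some split neighborhood which restricts to $\beta$ on every copy of $Z$.
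\end{enumerate}
\end{cor}

\begin{proof}
The limit of the affine open neighborhoods of $Z$ is $\Spec A$ for a Zariski pair $(A,I)$ with $Z=\Spec A/I$. In (1), the class comes from $H^n(A,I;\Lambda)$. In (2), the obstruction to extending $\beta$ lies in $H^{n+1}(A,I;\Lambda)$. We apply the theorem and descend to an open neighborhood.
\end{proof}

\begin{rem}
The bound $n\geq2$ in Theorem \ref{thm-main} is sharp. Let $A$ be a Dedekind domain with two maximal ideals and let $I$ be their intersection. The class in $H^1(A,I;\Lambda)$ defined by a nonconstant function $\Spec A/I\rightarrow\Lambda$ survives on every cover, since each connected component of a cover has points over both maximal ideals.
\end{rem}

\section{The exact sequence relating \'etale cohomology to fundamental groups}

\subsection{Aspherical morphisms.}

\begin{defn}\label{defn-aspherical}
A morphism of affine schemes $W\rightarrow Y$ is \emph{aspherical} if the following conditions hold for every cover $Y'\rightarrow Y$, with $W'=W\times_YY'$.
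\begin{enumerate}
\item[(a)] Any cover of $W'$ is dominated by the pull-back of a cover of $Y'$.
\item[(b)] For any $\Lambda$ and any $n\geq2$, each element of the kernel or of the cokernel of $H^n(Y',\Lambda)\rightarrow H^n(W',\Lambda)$ becomes zero after base change to a cover of $Y'$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop-aspherical}
Let $(A,I)$ be a Zariski pair. Then $\Spec A/I\rightarrow\Spec A$ is aspherical. If $I=fA$, then $\Spec A^h[1/f]\rightarrow\Spec A[1/f]$ is aspherical.
\end{prop}

\begin{proof}
In both cases, base change to a cover gives a morphism of the same type. This is clear in the first case. In the second, a cover of $A[1/f]$ is of the form $A'[1/f]$ for a finite $A$-algebra $A'$. Then $(A',fA')$ is a Zariski pair with henselization $A'\otimes_AA^h$. So we need only check (a) and (b) for $Y'=Y$. Condition (a) is Theorem \ref{thm-lift}, parts (1) and (3).

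In the first case, (b) follows from Theorem \ref{thm-main} and the exact sequence of the pair. In the second case, let $j$ and $i$ be the inclusions of $\Spec A[1/f]$ and $\Spec A/fA$ in $\Spec A$. The formation of $Rj_*$ commutes with base change to $A^h$, which is a filtered colimit of \'etale $A$-algebras. Hence Theorem \ref{thm-gabber} gives
$$R\Gamma(\Spec A/fA,i^*Rj_*\Lambda)\simeq R\Gamma(\Spec A^h[1/f],\Lambda).$$
The triangle $j_!\Lambda\rightarrow Rj_*\Lambda\rightarrow i_*i^*Rj_*\Lambda$ then yields an exact sequence
$$H^n(A,fA;\Lambda)\rightarrow H^n(A[1/f],\Lambda)\rightarrow H^n(A^h[1/f],\Lambda)\rightarrow H^{n+1}(A,fA;\Lambda),$$
compatible with passage to covers of $A$. So (b) follows again from Theorem \ref{thm-main}.
\end{proof}

\subsection{The exact sequence.}

\begin{thm}\label{thm-MV}
Let $(A,I)$ be a Zariski pair. Let $W\rightarrow Y$ be either $\Spec A/I\rightarrow\Spec A$, or $\Spec A^h[1/f]\rightarrow\Spec A[1/f]$ with $I=fA$. Then $Y$ is a $K(\pi,1)$ if and only if $W$ is.

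Suppose moreover that $W$ is connected. Then so is $Y$, and $\pi_1(W)\rightarrow\pi_1(Y)$ is injective. Let $\widetilde{W}$ and $\widetilde{Y}$ be the pro-finite \'etale universal covers, and let $F$ be a finite locally constant abelian sheaf on $Y$. Then
\begin{equation}\label{eq-coind}
H^n(\widetilde{Y},F)\simeq\Coind_{\pi_1(W)}^{\pi_1(Y)}H^n(\widetilde{W},F)\quad\mbox{for }n\geq1,
\end{equation}
and there is a long exact sequence
$$\cdots\rightarrow H^n(\pi_1(Y),F)\rightarrow H^n(Y,F)\oplus H^n(\pi_1(W),F)\rightarrow H^n(W,F)\rightarrow H^{n+1}(\pi_1(Y),F)\rightarrow\cdots$$
\end{thm}

\begin{proof}
We use conditions (a) and (b) of Definition \ref{defn-aspherical}. On a suitable cover, a finite locally constant sheaf is constant on each member of a finite partition into open and closed subsets. It is then a direct summand of a constant sheaf. By (a), this can be achieved by passing to a cover of $Y$, whether the sheaf is given on $Y$ or on $W$. For the first assertion it is therefore enough to consider classes of degree $n\geq2$ with constant coefficients.

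Suppose that $W$ is a $K(\pi,1)$ and let $\alpha\in H^n(Y,\Lambda)$. By (a), its restriction to $W$ vanishes after passing to a cover of $Y$. By (b), $\alpha$ dies on a further cover. Conversely, suppose that $Y$ is a $K(\pi,1)$ and let $\beta\in H^n(W,\Lambda)$. By (b), $\beta$ comes from a class on $Y$ after passing to a cover of $Y$. That class dies on a further cover, hence so does $\beta$.

Now let $W$ be connected. Its image contains all the closed points of $Y$, so $Y$ is connected. Set $\pi=\pi_1(Y)$ and $\pi'=\pi_1(W)$. By (a), the kernel of $\pi'\rightarrow\pi$ has a fixed point in every nonempty finite $\pi'$-set. It is therefore trivial. The $\pi$-torsor $V=W\times_Y\widetilde{Y}$ is induced from the $\pi'$-torsor $\widetilde{W}$, so that
$$H^n(V,F)=\Coind_{\pi'}^{\pi}H^n(\widetilde{W},F).$$
Passing to the colimit in (b), we see that $H^n(\widetilde{Y},F)\rightarrow H^n(V,F)$ is bijective for $n\geq2$. For $n=1$ both groups are zero. This proves (\ref{eq-coind}).

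Consider the complexes of discrete $\pi$-modules $C=R\Gamma(\widetilde{Y},F)$ and $D=R\Gamma(V,F)$. The map $C\rightarrow D$ is an isomorphism on cohomology in positive degrees. Hence there is an exact triangle
$$H^0(C)\longrightarrow C\oplus H^0(D)\longrightarrow D.$$
We apply $R\Gamma(\pi,-)$. By Hochschild--Serre, $C$ and $D$ give $R\Gamma(Y,F)$ and $R\Gamma(W,F)$. The module $H^0(C)$ gives $R\Gamma(\pi,F)$, and $H^0(D)$ gives $R\Gamma(\pi',F)$ by Shapiro's lemma. The long exact sequence follows.
\end{proof}

\begin{rem}
By the Hurewicz theorem, the second homotopy group of the profinite \'etale homotopy type of $Y$ is dual to $H^2(\widetilde{Y},\QQ/\ZZ)$. So (\ref{eq-coind}) shows that $\pi_2(Y)$ is the profinite $\pi_1(Y)$-module induced from $\pi_2(W)$.
\end{rem}

\subsection{$K(\pi,1)$ schemes in mixed characteristic.}\label{subsect-applications}

\begin{thm}\label{thm-Kpi1}
Let $A$ be a ring whose Jacobson radical contains an integer $N\geq2$. Then $\Spec A$ and $\Spec A[1/N]$ are $K(\pi,1)$ schemes.
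\end{thm}

\begin{proof}
We apply Theorem \ref{thm-MV} with $f=N$. The scheme $\Spec A/NA$ is a nilpotent thickening of $\coprod_{p\mid N}\Spec A/pA$, so it is a $K(\pi,1)$ by Theorem \ref{thm-achinger}. Hence so is $\Spec A$.

Lifting idempotents, we write $A^h=\prod_{p\mid N}A_p$, where $A_p$ is henselian along $p$. Then $A^h[1/N]=\prod_{p\mid N}A_p[1/p]$. Each $A_p$ is the filtered colimit of the henselizations along $p$ of its finitely generated subrings, and these are noetherian. By Theorem \ref{thm-achinger}, $\Spec A^h[1/N]$ is a $K(\pi,1)$. Hence so is $\Spec A[1/N]$.
\end{proof}

\begin{cor}
Let $\mathcal{X}$ be a scheme and let $x\in\mathcal{X}$ be a point of residue characteristic $p>0$. Then $\Spec B[1/p]$ is a $K(\pi,1)$ for $B=\mathcal{O}_{\mathcal{X},x}$, and more generally for any integral $\mathcal{O}_{\mathcal{X},x}$-algebra $B$.

In particular, let $F$ be a finite locally constant abelian sheaf on $\mathcal{X}[1/p]$ and let $\alpha\in H^n(\mathcal{X}[1/p],F)$ with $n\geq1$. Then $x$ has a Zariski open neighborhood $U$ such that $\alpha$ dies on a cover of $U[1/p]$.
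\end{cor}

\begin{proof}
The prime $p$ lies in the Jacobson radical of $B$, so Theorem \ref{thm-Kpi1} applies. The second claim follows because $\Spec\mathcal{O}_{\mathcal{X},x}[1/p]$ is the limit of the schemes $U[1/p]$, where $U$ runs over the affine open neighborhoods of $x$.
\end{proof}

\end{document}
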